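# Parametric Matching Has Subexponentially Many Breakpoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the edge costs of a graph on $n$ vertices depend affinely on one parameter. The minimum cost of a perfect matching is then a piecewise linear function. For bipartite graphs, counting its pieces amounts to counting the vertices of a planar projection of the Birkhoff polytope. The best known upper bound was $2^{O(n)}$, and it was open whether $2^{\Omega(n)}$ pieces can occur. We show that they cannot: there are at most $2^{O(\sqrt n\log n)}$ pieces. We cut the space of costs into regions by comparing short cycles. Vertex potentials then show that, within one region, the edges used by optimal matchings form a graph with a small separator. The method also gives subexponential bounds for flows with polynomial capacities, for non-bipartite graphs, and for several parameters.

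## 1 Introduction

In the parametric assignment problem, every edge $e$ of a bipartite graph on $n$ vertices has a cost $a_e+\lambda b_e$, and we ask for a cheapest perfect matching for every $\lambda\in\mathbb R$. The problem arises whenever two criteria, such as time and money, are traded off at an unknown rate. The optimal cost is a concave piecewise linear function of $\lambda$. Each piece can be found in polynomial time, so the complexity of the problem is governed by the number of pieces.

Up to a factor of two, the largest possible number of pieces is the *shadow complexity* of the Birkhoff polytope, that is, the largest number of vertices of a linear image of this polytope in the plane. Hrubeš and Yehudayoff [8] showed that it lies between $2^{\Omega(\log^2 n)}$ and $2^{O(n)}$, and they posed its growth as an open problem. The question also matters for algebraic complexity, because the Birkhoff polytope is the Newton polytope of the determinant. The $\tau$-conjecture for Newton polygons [10] predicts a bound of $2^{\tilde O(\sqrt n)}$, so a lower bound of $2^{\Omega(n)}$ would refute that conjecture [8].

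**Our results.** We prove that there are at most $2^{O(\sqrt n\log n)}$ pieces. This rules out growth of order $2^{\Omega(n)}$ and establishes the prediction of the $\tau$-conjecture unconditionally. To our knowledge, no bound of the form $2^{o(n)}$ was known. We do not determine the exact growth. In particular, it remains open whether the number of pieces is quasi-polynomial.

Our proof bears some resemblance to the approach of Klimm and Warode [9] to parametric Wardrop equilibria. They certify the solutions along a line by vertex potentials, subdivide the space into polyhedral regions, and bound the number of steps by the number of regions met. Their regions are so fine that the solution is linear in each of them, and exponentially many may be met.

We also use potentials and regions, but our regions are much coarser. They are defined by comparing the costs of cycles of length $O(\sqrt n)$, so a line meets only $n^{O(\sqrt n)}$ of them. The optimal matching may change many times inside a region. However, the potentials show that the edges it uses cannot form a graph of small diameter. That graph therefore has a small separator, and we can recurse.

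The same argument yields three further bounds.

- For minimum cost flows with integer capacities at most $U$, there are at most $U^{O(1)}2^{O(\sqrt{n\log(nU)}\log n)}$ pieces.
- For perfect matchings in arbitrary graphs, there are at most $2^{O(\sqrt n\log^{3/2}n)}$ pieces.
- For perfect matchings in arbitrary graphs with $d$ parameters, there are at most $2^{O(\sqrt{dn}\log^2 n)}$ pieces.

**Further related work.** For parametric shortest paths, the number of pieces is $n^{\Theta(\log n)}$. The upper bound is due to Gusfield [7] and the lower bound to Carstensen [2]; see also [13]. This is the source of the lower bound for matchings. For flows with exponentially large capacities, exponentially many pieces occur [3, 17]. The nested Braess networks of [9] show the same behavior for Wardrop equilibria. Mulmuley [12] used the number of pieces to prove lower bounds for parallel algorithms without bit operations.

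Several of our tools come from other contexts. Tardos [16] used reduced costs to show that a coarse approximation of the costs already excludes some edges. Fenner, Gurjar and Thierauf [6] studied the union of optimal matchings through the costs of its short cycles. Svensson and Tarnawski [15] extended this to general graphs by contracting tight odd sets, and we follow them in §5. Our separators come from standard ball growing [1, 11]. The fact that pieces add over independent subproblems also underlies the bounds in [7, 8].

**Organization of the paper.** We introduce potentials and regions in §2 and prove the bound for bipartite graphs in §3. We treat flows in §4, non-bipartite graphs in §5, and several parameters in §6.

## 2 Preliminaries

We consider simple graphs $G=(V,E)$, and in §4 simple directed graphs, where $n=|V|$ is sufficiently large. Logarithms are binary. We identify sets of edges with their incidence vectors. We write $\delta(S)$ for the set of edges with exactly one end in $S$, and $z(F)=\sum_{e\in F}z_e$.

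Our analysis is recursive, so we need a notion of subproblem. An *instance* $J$ consists of a finite set of *solutions* in $\mathbb Z^E$ and a *size* $k(J)\in\{1,\dots,n\}$. For matchings, every nonempty set $W\subseteq V$ is an instance of size $|W|$, whose solutions are the perfect matchings of $G[W]$.

A solution is *the optimum* of $J$ for $c\in\mathbb R^E$ if it is strictly cheaper under $c$ than every other solution. For $\mathcal C\subseteq\mathbb R^E$, let $\mathrm{Opt}(J,\mathcal C)$ be the set of solutions that are the optimum for some $c\in\mathcal C$.

**Potentials.** We use the following form of linear programming duality; see [14].

**Lemma 1.** Let $M$ be a cheapest perfect matching of a bipartite graph under costs $c$. Then there are vertex potentials $\pi$ such that the reduced costs $\bar c_{vw}=c_{vw}-\pi_v-\pi_w$ are nonnegative on all edges and zero on $M$.

Note that $c^\top z=\bar c^\top z$ whenever $z(\delta(v))=0$ for all vertices $v$.

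**Problem statement and variants.** We study the output size of the following problem.

> **Parametric Matching**
>
> **Given:** a graph $G$ with a perfect matching, and vectors $a,b\in\mathbb R^E$.
>
> **Find:** the linear pieces of $f(\lambda)=\min\{(a+\lambda b)^\top M : M\text{ a perfect matching of }G\}$.

With $d$ parameters, the costs range over an affine subspace of dimension at most $d$. The pieces are then the maximal full-dimensional domains on which $f$ is affine.

A linear image of the perfect matching polytope in $\mathbb R^{d+1}$ has at most twice as many vertices as the largest possible number of pieces. Indeed, every vertex is the unique minimizer of a linear function whose first coefficient is $1$ or $-1$.

The next lemma allows us to ignore ties.

**Lemma 2.** If the optimal value of an instance $J$ has $p$ pieces on an affine subspace $\mathcal A$, then $|\mathrm{Opt}(J,\mathcal A')|\ge p$ for some translate $\mathcal A'$ of $\mathcal A$.

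*Proof.* Choose a relative interior point of each piece. The cost of any minimizer at that point agrees with the optimal value on the whole piece. Hence different points have disjoint sets of minimizers.

Now translate by $\varepsilon w$, where $w$ takes distinct values on the solutions and $\varepsilon>0$ is small. Each chosen point then has a unique minimizer, which is one of its former minimizers. ∎

**Regions.** We fix an integer $r\ge\log n$, to be chosen later, and put
$$\gamma=\frac{\log n}{r}\le 1,\qquad \ell=18r,\qquad K=(nU)^7 .$$
Here $U=1$, except in §4. A vector $z\in\mathbb Z^E$ is *short* if $\|z\|_1\le\ell$. Two cost vectors lie in the same *region* if they give the same sign to every expression
$$K\,c^\top z-j\,c^\top z',\qquad z,z'\text{ short},\quad j\in\{-K,\dots,K\}.\tag{1}$$
Regions are closed under multiplication by positive numbers.

**Lemma 3.** An affine subspace of dimension at most $d$ meets at most $U^{O(d)}n^{O(dr)}$ regions.*Proof.* There are $N\le(2K+1)(2|E|+1)^{2\ell}$ expressions in (1). In $d$ variables, $N$ affine functions have at most $(2N+1)^d$ sign patterns. ∎

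## 3 The Basic Bound

In this section, we prove the bound for bipartite graphs and one parameter. It suffices to count the optima within a single region. We do this in three steps, each stated generally enough to be reused later.

**Stability.** The first step gives a criterion under which the optimum cannot change inside a region.

**Lemma 4.** Let $\mathcal C$ be contained in one region and let $\mathcal F=\mathrm{Opt}(J,\mathcal C)$. Suppose there are a set $Z$ of short vectors and a number $Q>0$ with $Q^2<K$ such that the following hold.

1. For all $x,x'\in\mathcal F$, the difference $x'-x$ is a linear combination of vectors in $Z$ whose coefficients have absolute sum at most $Q$.
2. If $x\in\mathcal F$ is the optimum for $c$, then $|c^\top z|\le Q\max_{x'\in\mathcal F}c^\top(x'-x)$ for all $z\in Z$.

Then $|\mathcal F|\le1$.

*Proof.* Suppose $|\mathcal F|\ge2$. For each $x\in\mathcal F$, choose a vector $c_x$ in the region for which $x$ is the optimum. Since $c_x$ strictly prefers $x$ to another member of $\mathcal F$, condition 1 shows that $c_x$ does not vanish on $Z$. We scale it so that $\max_{z\in Z}|c_x^\top z|=1$.

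Fix $x\in\mathcal F$ and $z^*\in Z\cup(-Z)$ with $c_x^\top z^*=1$. Let $x'\in\mathcal F$. The vectors $c_x$ and $c_{x'}$ agree on the signs in (1) with $z'=z^*$. The signs for $j=\pm K$ give $|c_{x'}^\top z|\le c_{x'}^\top z^*$ for all $z\in Z$, so $c_{x'}^\top z^*=1$.

For each $z\in Z$, the signs now place $c_x^\top z$ and $c_{x'}^\top z$ in a common interval $[j/K,(j+1)/K]$. Using the optimality of $x'$ for $c_{x'}$ and then condition 1, we obtain
$$c_x^\top(x'-x)\le(c_x-c_{x'})^\top(x'-x)\le Q/K .$$
This holds for every $x'\in\mathcal F$. Condition 2 therefore gives $1=c_x^\top z^*\le Q^2/K<1$, a contradiction. ∎

Intuitively, the cost vectors of a region are so similar that all their optima are nearly optimal for each of them. Condition 2 turns this into the statement that every vector in $Z$ is nearly free, which contradicts the normalization.

**Separators.** Consider a graph $H$ with node weights $w(v)\in\{1,\dots,r\}$ and total weight $k\le n$. We call $H$ *compact* if any two nodes are joined by a path whose nodes have total weight at most $4r$. In particular, a compact graph is connected. Until §5, all weights equal one.

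**Lemma 5.** If $H$ is not compact, then there are node sets $L\subseteq B$ such that no node of $B\setminus L$ has a neighbor outside $B$, and the number $\alpha=w(B)-|L|$ satisfies
$$\alpha\ge1,\qquad |L|\le\gamma\alpha,\qquad w(B)\le\min\{2\alpha,\,k/2\}.$$

*Proof.* Let $d_u(v)$ be the least weight of a path from $u$ to $v$, counting both ends, or $\infty$ if there is no such path. Choose $u,u'$ with $d_u(u')>4r$. The sets $\{v:d_u(v)\le2r\}$ and $\{v:d_{u'}(v)\le2r\}$ are disjoint, so we may assume that the first has weight at most $k/2$.

Say that a node $v$ with $d_u(v)<\infty$ *covers* the integers $j$ with $d_u(v)-w(v)<j\le d_u(v)$. Let $\phi(i)$ be the number of pairs $(v,j)$ such that $v$ covers $j$ and $j\le i$. Then $\phi(1)\ge1$ and
$$\phi(r+1)\le n=2^{\gamma r}\le(1+\gamma)^r .$$
Hence some $i\in\{2,\dots,r+1\}$ satisfies $\phi(i)\le(1+\gamma)\phi(i-1)$.

Put $B=\{v:d_u(v)-w(v)<i\}$, and let $L$ be the set of nodes covering $i$. Every $v\in B$ has $d_u(v)\le2r$, so $w(B)\le k/2$. If $v\in B\setminus L$ and $v'$ is a neighbor of $v$, then $d_u(v')-w(v')\le d_u(v)<i$, so $v'\in B$.

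Only nodes of $B$ cover integers below $i$, and every node of $L$ also covers $i$. Thus $1\le\phi(i-1)\le\alpha$. It follows that $|L|=\phi(i)-\phi(i-1)\le\gamma\alpha$. Finally, $w(B)=\alpha+|L|\le2\alpha$. ∎

**Counting.** Once we know how a solution behaves on a separator, the two sides can be optimized independently. We record this as follows.

**Definition 6.** Let $J$ be an instance of size $k$, and let $\mathcal C\subseteq\mathbb R^E$. A *$\beta$-split* of $J$ consists of an integer $\alpha\ge1$ and a list of at most $2^{\beta\alpha}$ triples $(J_1,J_2,x_0)$, where $J_1,J_2$ are instances and $x_0\in\mathbb Z^E$. We require two properties.

1. Every triple satisfies $\alpha\le k(J_1)\le\min\{2\alpha,k/2\}$ and $k(J_2)\le k-\alpha$.
2. If $x$ is the optimum of $J$ for $c\in\mathcal C$, then $x=x_0+x_1+x_2$ for some triple on the list, where $x_i$ is the optimum of $J_i$ for the same $c$.

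**Lemma 7.** Let $\mathcal C$ be a subset of a line. Consider a class of instances in which every $J$ with $|\mathrm{Opt}(J,\mathcal C)|\ge2$ has a $\beta$-split into instances of the class. Then every instance $J$ of size $k$ in the class satisfies $|\mathrm{Opt}(J,\mathcal C)|\le k^22^{\beta k}$.

*Proof.* We use induction on $k$ and may assume that $J$ has a split. Fix a triple and write $k_i=k(J_i)$. Since $\alpha\le k/2$, both $k_1$ and $k_2$ are at most $k-\alpha$. Moreover,
$$k_1^2+k_2^2\le\alpha k+k(k-\alpha)=k^2 .$$

The cost vectors for which a given solution is the optimum form a convex set. As we move along the line, an optimum of $J_i$ that has been left therefore never returns. So the number of pairs $(x_1,x_2)$ that are optima for a common $c\in\mathcal C$ is at most
$$|\mathrm{Opt}(J_1,\mathcal C)|+|\mathrm{Opt}(J_2,\mathcal C)|\le k^22^{\beta(k-\alpha)} .$$
Summing over at most $2^{\beta\alpha}$ triples proves the claim. ∎

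We now apply the three steps to bipartite matchings.

**Lemma 8.** Let $G$ be bipartite and let $\mathcal C$ be contained in one region. Every instance $W$ with $|\mathrm{Opt}(W,\mathcal C)|\ge2$ has a $\gamma$-split.

*Proof.* Let $\mathcal F=\mathrm{Opt}(W,\mathcal C)$. Let $H$ be the graph on $W$ whose edges are those used by some matching in $\mathcal F$.

We first show that $H$ is not compact. Suppose it is, and take a breadth-first spanning tree. Every non-tree edge $e$ closes an even cycle with at most $\min\{8r,n\}$ edges. Let $z_e$ be the vector with alternating entries $\pm1$ on this cycle and entry $+1$ on $e$. These vectors are short. We check the conditions of Lemma 4 for the set $Z$ of all $z_e$ and $Q=n$.

Let $M,N\in\mathcal F$, and consider
$$N-M-\sum_e(N-M)_e\,z_e ,$$
where $e$ ranges over the non-tree edges. This vector is supported on the tree and sums to zero at every vertex. It is therefore zero. Since $\|N-M\|_1\le n$, condition 1 holds.

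Next, let $M\in\mathcal F$ be the optimum for $c$, and put $g=\max_{N\in\mathcal F}c^\top(N-M)$. Take the reduced costs $\bar c$ from Lemma 1, applied to $G[W]$. Every edge $e$ of $H$ lies in some $N\in\mathcal F$, so
$$0\le\bar c_e\le\bar c^\top N=c^\top(N-M)\le g .$$
Thus $|c^\top z|=|\bar c^\top z|\le ng$ for every $z\in Z$, which is condition 2. Lemma 4 now contradicts $|\mathcal F|\ge2$.

So $H$ is not compact, and Lemma 5 provides $B$, $L$ and $\alpha$. For $M\in\mathcal F$, let $W_1$ be the set of vertices of $B$ whose partner in $M$ also lies in $B$. Then $B\setminus L\subseteq W_1\subseteq B$. There are at most $2^{|L|}\le2^{\gamma\alpha}$ such sets, and each satisfies $\alpha\le|W_1|\le\min\{2\alpha,|W|/2\}$.

No edge of $M$ leaves $W_1$. If $M$ is the optimum of $W$ for $c$, its two parts must be the optima of $W_1$ and $W\setminus W_1$ for $c$. The triples $(W_1,W\setminus W_1,0)$ therefore form a $\gamma$-split. ∎

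**Theorem 9.** For a bipartite graph on $n$ vertices, the minimum cost of a perfect matching under costs $a+\lambda b$ has at most $2^{O(\sqrt n\log n)}$ linear pieces. The same bound holds for the shadow complexity of the Birkhoff polytope of order $n$.

*Proof.* By Lemma 2, it suffices to bound the number of optima on an arbitrary line. By Lemma 3, the line meets $n^{O(r)}$ regions. By Lemmas 7 and 8, each region contributes at most $n^22^{\gamma n}$ optima. The total is
$$2^{O(r\log n+(n\log n)/r)},$$
and we choose $r=\lceil\sqrt n\rceil$. The Birkhoff polytope of order $n$ is the perfect matching polytope of $K_{n,n}$. ∎

**Time complexity.** The method of Eisner and Severance [5] finds all $p$ pieces with $O(p)$ optimizations at fixed parameter values. For rational input, the whole function $f$ can thus be computed in time $2^{O(\sqrt n\log n)}$ times a polynomial in the input size.

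## 4 Capacities and Directed Networks

We now let $G$ be a directed graph with incidence matrix $\Gamma$ and integer capacities $0\le u_e\le U$, where $U\ge1$. An instance is a triple $(W,F,y)$ consisting of a nonempty vertex set $W$, a set $F$ of arcs inside $W$, and an integer excess vector $y$. Its size is $|W|$. Its solutions are the integer vectors $x$ supported on $F$ with $0\le x\le u$ and $\Gamma x=y$.

By total unimodularity, an optimal solution $x$ is also optimal among real flows. Hence there are potentials $\pi$ whose reduced costs $\bar c=c-\Gamma^\top\pi$ satisfy, for $e\in F$,
$$\bar c_e>0\ \Rightarrow\ x_e=0,\qquad\qquad \bar c_e<0\ \Rightarrow\ x_e=u_e ;$$
see [14]. Every other solution $x'$ then satisfies
$$c^\top(x'-x)=\sum_{e\in F}|\bar c_e|\,|x'_e-x_e| .\tag{2}$$

**Lemma 10.** Let $\mathcal C$ be contained in one region. Every flow instance with at least two optima for $\mathcal C$ has a $\gamma\log(2nU)$-split.

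*Proof.* Let $\mathcal F$ be the set of these optima for the instance $(W,F,y)$. Call an arc *variable* if two members of $\mathcal F$ differ on it. Let $H$ be the undirected multigraph on $W$ formed by the variable arcs.

Suppose $H$ is compact. Let $Z$ consist of the signed incidence vectors of the fundamental cycles of a breadth-first spanning tree. These vectors are short and have at most $n$ nonzero entries.

For $x,x'\in\mathcal F$, the difference $x'-x$ is a circulation on $H$. Its coefficients with respect to $Z$ are, up to sign, its entries on the non-tree arcs. Their absolute sum is at most $n^2U$.

Now let $x\in\mathcal F$ be the optimum for $c$, and put $g=\max_{x'\in\mathcal F}c^\top(x'-x)$. For each variable arc $e$, some $x'\in\mathcal F$ has $|x'_e-x_e|\ge1$, so (2) gives $|\bar c_e|\le g$. Therefore $|c^\top z|=|\bar c^\top z|\le ng$ for all $z\in Z$. Lemma 4 with $Q=n^2U$ yields a contradiction.

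Hence Lemma 5 provides $B$, $L$ and $\alpha$. Let $F_1$ be the set of variable arcs with both ends in $B$, and let $F_2$ be the set of remaining variable arcs. All arcs of $F_2$ lie inside $W_2=W\setminus(B\setminus L)$. Write each $x\in\mathcal F$ as $x_0+x_1+x_2$, where $x_i$ is its restriction to $F_i$ for $i=1,2$. The remainder $x_0$ does not depend on $x$.

We have $\Gamma x_1+\Gamma x_2=y-\Gamma x_0$. The first term vanishes outside $B$, and the second vanishes on $B\setminus L$. Both terms are therefore determined by the entries of $\Gamma x_1$ on $L$. These entries are integers of absolute value at most $(n-1)U$, so there are at most $(2nU)^{|L|}$ possibilities.

For each possibility, we list $J_1=(B,F_1,\Gamma x_1)$, $J_2=(W_2,F_2,\Gamma x_2)$ and $x_0$. Replacing $x_i$ by another solution of $J_i$ gives another solution of the original instance. So if $x$ is the optimum for $c$, then $x_1$ and $x_2$ are the optima of $J_1$ and $J_2$ for $c$. The sizes $|B|$ and $|W|-\alpha$ satisfy Definition 6. ∎

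**Theorem 11.** In a network with $n$ vertices, integer excesses, and integer capacities at most $U$, the minimum cost of a flow under costs $a+\lambda b$ has at most
$$U^{O(1)}\,2^{O(\sqrt{n\log(nU)}\,\log n)}$$
linear pieces.

*Proof.* Lemmas 2, 3, 7 and 10 give the bound $U^{O(1)}n^{O(r)}2^{\gamma n\log(2nU)}$. Choose $r=\lceil\sqrt{n\log(2nU)}\rceil$. ∎

In particular, any family of networks with $2^{\Omega(n)}$ pieces needs capacities with $\Omega(n/\log^2n)$ bits.

## 5 Non-bipartite Graphs

In a general graph, vertex potentials alone do not certify optimality. By Edmonds' theorem [4], the perfect matching polytope of $G[W]$ is described by $x\ge0$, the equations $x(\delta(v))=1$, and the inequalities $x(\delta(S))\ge1$ for odd sets $S\subseteq W$.

Let $\mathcal F$ be a nonempty family of perfect matchings of $G[W]$. Call an odd set $S$ *tight* if every member of $\mathcal F$ has exactly one edge in $\delta(S)$. We use the standard uncrossing lemma, applied to the smallest face containing $\mathcal F$; see [15].

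**Lemma 12.** There is a laminar family $\mathcal L$ of tight sets, containing all singletons, with the following property. If $z$ is supported on $\bigcup\mathcal F$ and $z(\delta(S))=0$ for all $S\in\mathcal L$, then $z(\delta(S))=0$ for every tight set $S$.

We may replace every member of $\mathcal L$ with more than $|W|/2$ vertices by its complement. This preserves its cut, and the family remains laminar. The maximal members then partition $W$. We call them *blocks*.

**Lemma 13.** Assume $\ell\le n$, and let $\mathcal C$ be contained in one region. Every matching instance $W$ with $|\mathrm{Opt}(W,\mathcal C)|\ge2$ has a $(\gamma\log n)$-split.

*Proof.* Let $\mathcal F=\mathrm{Opt}(W,\mathcal C)$, with blocks as above. All triples below have the form $(W_1,W\setminus W_1,0)$, where no edge of the matching under consideration leaves $W_1$. The second property of Definition 6 then follows as in Lemma 8.

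Suppose first that some block $S$ has more than $r$ vertices. Each $M\in\mathcal F$ matches exactly one vertex $v\in S$ to the outside. Take $W_1=S\setminus\{v\}$ and $\alpha=|S|-1\ge r$. There are at most $n\le2^{\alpha\gamma\log n}$ choices, so this is the required split.

Now assume that all blocks have at most $r$ vertices. Let $H$ be the multigraph whose nodes are the blocks, weighted by their sizes, and whose edges are the edges of $\bigcup\mathcal F$ between different blocks.

If $H$ is not compact, take $B$, $L$ and $\alpha$ from Lemma 5. For $M\in\mathcal F$, let $W_1$ be the union of the blocks in $B$, minus the vertices that $M$ matches outside this union. Only blocks in $L$ lose a vertex, and each loses at most one. Hence $\alpha\le|W_1|\le w(B)$, and there are at most $(r+1)^{|L|}\le2^{\alpha\gamma\log n}$ choices. Again we have the required split.

It remains to exclude that $H$ is compact. Let $\Lambda$ be the space of vectors $z$ supported on $\bigcup\mathcal F$ with $z(\delta(S))=0$ for all $S\in\mathcal L$. We apply Lemma 4 with $Q=n^3$ and with $Z$ the set of all short vectors in $\Lambda$.

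*Condition 2.* Choose at most $|E|+1\le n^2$ members of $\mathcal F$ with the same affine hull as $\mathcal F$, and let $\bar x$ be their average. An inequality of Edmonds' description that is not tight on all of $\mathcal F$ has slack at least one at some chosen member. It therefore has slack at least $1/n^2$ at $\bar x$.

Let $z\in Z$. By Lemma 12, adding a multiple of $z$ preserves all constraints that are tight on $\mathcal F$. Since $\|z\|_1\le\ell$, both points $\bar x\pm z/(n^2\ell)$ lie in the polytope. If $M\in\mathcal F$ is the optimum for $c$, it follows that
$$|c^\top z|\le n^2\ell\,c^\top(\bar x-M)\le n^3\max_{N\in\mathcal F}c^\top(N-M).$$

*Condition 1.* Consider an edge $e$ of $H$ between blocks $S$ and $S'$, and a matching $M\in\mathcal F$ containing $e$. Let $M^e$ be the set of edges of $M$ that meet $S\cup S'$. It is a perfect matching of $S\cup S'$, with $(|S|+|S'|)/2\le r$ edges. For $T\in\mathcal L$, the value $M^e(\delta(T))$ is one if $T\subseteq S\cup S'$ and zero otherwise.

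For each $e$, fix one such set and call it $\hat e$. Every difference $M^e-\hat e$ then belongs to $Z$.

For a vector $\xi$ on the edges of $H$, put $\hat\xi=\sum_e\xi_e\hat e$, and let $\partial\xi$ be the vector of its sums at the nodes of $H$. If $\partial\xi=0$, then $\hat\xi\in\Lambda$.

Let $M,N\in\mathcal F$. Their edges between blocks form perfect matchings $M',N'$ of $H$. With $\xi=N'-M'$, we have $\partial\xi=0$ and
$$N-M=\sum_{e\in N'}(N^e-\hat e)-\sum_{e\in M'}(M^e-\hat e)+\hat\xi .\tag{3}$$

To decompose $\hat\xi$, fix a root block $R$. For every block $S\ne R$, choose a path from $S$ to $R$ of weight at most $4r$. Let $p_S$ have alternating entries $\pm1$ along this path, starting with $+1$ at $S$. Put $p_R=0$. For an edge $e$ between $S$ and $S'$, with unit vector $\chi_e$, define
$$q_e=\chi_e-p_S-p_{S'} .$$
The vector $\partial q_e$ vanishes except at $R$, where it has a value $\tau_e\in\{-2,0,2\}$. From $\partial\xi=0$ we get $\sum_e\xi_eq_e=\xi$, and hence $\sum_e\xi_e\tau_e=0$.

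If some edge $f$ has $\tau_f\ne0$, put $q'_e=q_e-(\tau_e/\tau_f)q_f$ for all $e$. Otherwise put $q'_e=q_e$. In both cases $q'_e$ is integral, $\partial q'_e=0$, and $\sum_e\xi_eq'_e=\xi$.

We have $\|\hat p_S\|_1\le4r$, so $\|\hat q_e\|_1\le9r$ and $\|\hat q'_e\|_1\le18r=\ell$. Thus $\hat q'_e\in Z$. Substituting $\hat\xi=\sum_e\xi_e\hat q'_e$ into (3) expresses $N-M$ through vectors of $Z$, with coefficients of absolute sum at most $2n$.

Lemma 4 now contradicts $|\mathcal F|\ge2$. ∎

**Theorem 14.** For an arbitrary graph on $n$ vertices, the minimum cost of a perfect matching under costs $a+\lambda b$ has at most $2^{O(\sqrt n\log^{3/2}n)}$ linear pieces.

*Proof.* Lemmas 2, 3, 7 and 13 give the bound $2^{O(r\log n+(n\log^2n)/r)}$. Choose $r=\lceil\sqrt{n\log n}\rceil$. ∎

## 6 Multiple Parameters

Lemma 13 holds for every subset of a region. Only Lemma 7 used that the costs lie on a line. Without this assumption, the numbers of optima on the two sides of a split multiply instead of adding. This costs one logarithmic factor in the exponent.

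**Lemma 15.** Assume $\ell\le n$, and put $\beta=\gamma\log n$. For every region $\mathcal C$, a matching instance of size $k$ has at most $2^{\beta k\log k}$ optima for $\mathcal C$.

*Proof.* We use induction on $k$. If there are at least two optima, take the split from Lemma 13. The sizes in each triple satisfy $k_1+k_2=k$ and $\alpha\le k_1\le k/2$. Each triple accounts for at most $2^{\beta(k_1\log k_1+k_2\log k_2)}$ optima, and
$$\alpha+k_1\log k_1+k_2\log k_2\le k_1+k_1(\log k-1)+k_2\log k=k\log k .$$
Summing over at most $2^{\beta\alpha}$ triples completes the induction. ∎

**Theorem 16.** Let the edge costs of an arbitrary graph on $n$ vertices depend affinely on $d\ge1$ parameters. The minimum cost of a perfect matching has at most $2^{O(\sqrt{dn}\log^2n)}$ linear pieces.

*Proof.* For $d>n$, the bound follows because there are at most $n^n$ perfect matchings. For $d\le n$, Lemmas 2, 3 and 15 give the bound
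$$2^{O(dr\log n+(n\log^3n)/r)} .$$
Choose $r=\lceil\sqrt{n/d}\,\log n\rceil$. This satisfies $r\ge\log n$, and also $\ell\le n$ for large $n$. ∎

The number of pieces is thus $2^{o(n)}$ whenever $d=o(n/\log^4n)$. This threshold is optimal up to the logarithmic factor, since $n/4$ disjoint four-cycles, each with its own parameter, give $2^{n/4}$ pieces.
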